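\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\bf Z}}
\def\qp{{{\bf Q}_p}}
\def\O{{\mathcal O}}
\def\DD{{\bf D}}
\def\LL{{\rm L}}
\def\TT{{\mathcal T}}
\def\CC{{\mathcal C}}
\def\SS{{\mathcal S}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Finite resolutions modulo $p$ and principal series}
\author{Claude}
\date{Autonomous unpublished manuscript}

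\begin{abstract}
Let $G$ be a split reductive group over a finite extension $F\ne\qp$ of $\qp$. Consider a complex of smooth mod $p$ representations of $G$ built from finitely generated compact inductions. We show that it vanishes as soon as it has no Ext groups into representations induced from characters of parabolic subgroups. We also show that it is admissible exactly when its cohomology is built from subquotients of principal series. This extends a theorem of Schraen and Wu from ${\rm GL}_2$ to all split groups, and gives a nilpotence theorem of the kind predicted by the categorical $p$-adic Langlands conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result}
Let $F$ be a finite extension of $\qp$, let $k=\overline{\bf F}_p$, and let $G$ be the group of $F$-points of a split connected reductive group. A smooth $k$-representation of $G$ can be small in two ways. It can be admissible, like the representations in the cohomology of Shimura varieties. Or it can be resolved by representations $\cind_C^G\sigma$, with $C$ compact open and $\sigma$ finite-dimensional. Complexes of the second kind arise when one reduces locally algebraic representations modulo $p$.

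For ${\rm GL}_2(\qp)$, the irreducible admissible representations are small in both ways \cite{Br}. This coincidence underlies Colmez's functor \cite{Co}, and hence Dospinescu's description \cite{Do} of the self-extensions of a Banach representation which are completions of their locally algebraic vectors. We determine what is left of it, for every $G$, when $F\neq\qp$.

Let $P$ be an object of the bounded derived category $D^b(G)$ of smooth representations. We say that $P$ is

$\bullet$ \emph{finite} (or of type $FP_\infty$) if each $\Ext^i_G(P,-)$ commutes with filtered colimits of smooth representations;

$\bullet$ \emph{admissible} if each $H^i(P)$ is admissible;

$\bullet$ \emph{principal} if each $H^i(P)$ has finite length and all its constituents are subquotients of principal series $\Ind_B^G\chi$.

Bounded complexes of finite sums of representations $\cind_C^G\sigma$ are finite, and so are all compact objects of the derived category. Let $\Sigma(P)$ be the set of pairs $(Q,\chi)$ such that
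$$\Ext^*_G(P,\Ind_Q^G\chi)\ne0,$$
where $Q$ is a standard parabolic subgroup (possibly $G$) and $\chi$ is a smooth character of its Levi quotient.

\begin{theorem}\label{main}
Suppose that $F\ne\qp$, and let $P$ be a finite complex.

a) $P=0$ if and only if $\Sigma(P)$ is empty.

b) The following are equivalent: {\rm(i)} $P$ is admissible; {\rm(ii)} $P$ is principal; {\rm(iii)} $\Sigma(P)$ is a finite set.

Conversely, every principal complex is finite.
\end{theorem}

There is no hypothesis on $p$, and no genericity hypothesis.

\begin{remark}
The theorem is false for ${\rm GL}_2(\qp)$, because of the supersingular representations. We do not obtain a classification of the finite admissible complexes for $F=\qp$ in higher rank. The next theorem is what our method gives for all $F$.
\end{remark}

Call $P$ \emph{cuspidal} if $\Ext^*_G(P,\Ind_Q^G\tau)=0$ for every proper parabolic subgroup $Q$ and every smooth representation $\tau$ of its Levi quotient.

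\begin{theorem}\label{main2}
Let $F$ be arbitrary, and let $P$ be a finite complex.

a) If $G$ is semisimple and $P$ is cuspidal, then $P$ is admissible.

b) If $P\ne0$, then $\Ext^*_G(P,\pi)\ne0$ for some irreducible admissible $\pi$.
\end{theorem}

\subsection{Link with the categorical conjecture and generalization of a theorem of Schraen and Wu}
Schraen \cite{Sc} (for $F$ quadratic) and Wu \cite{Wu} proved that supersingular representations of ${\rm GL}_2(F)$ are not finitely presented when $F\ne\qp$. For this group, finitely presented representations with a central character are finite in our sense, by Shotton's coherence theorem \cite{Sh}. Their result is therefore contained in the following immediate consequence of Theorem \ref{main}.

\begin{corollary}
Suppose that $F\ne\qp$. Let $\pi$ be an admissible representation of $G$ with a left resolution, possibly infinite, by finite sums of representations $\cind_C^G\sigma$. Then $\pi$ has finite length and all its constituents are subquotients of principal series.
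\end{corollary}

Emerton, Gee and Hellmann \cite{EGH} conjecture that finitely presented complexes for ${\rm GL}_n(F)$ embed fully faithfully into coherent complexes on a stack of Galois representations. For ${\rm GL}_2(\qp)$, see \cite{DEG}. Such an embedding would force the source to behave like a category of coherent sheaves: nonzero objects would have nonzero fibres, and endomorphism rings would satisfy polynomial identities up to nilpotents. Theorem \ref{main} provides a family of fibres without using Galois representations, and we deduce the second property from it.

\begin{corollary}\label{nilp}
Suppose that $F\ne\qp$, and let $P$ be a finite complex.

a) An endomorphism of $P$ which is nilpotent on every $\Ext^i_G(P,\Ind_Q^G\chi)$ is nilpotent.

b) If $P$ is compact, then the quotient of $\End(P)$ by a nil ideal embeds into a product of matrix algebras over $k$ of bounded size.
\end{corollary}

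We do not construct the conjectural functor. Theorem \ref{main} a) does show that a candidate is conservative as soon as it is injective on the groups $\Ext^i_G(P,\Ind_Q^G\chi)$.

\subsection{Ingredients of the proof}
The proof compares two dualities. Let $G$ be semisimple of rank $r$. Bernstein's duality $\DD^n=\Ext^n_G(-,C_c^\infty(G))$ vanishes on representations for $n>r$, because the building has dimension $r$. Kohlhaase's smooth duality $S^n$ is nonzero on an admissible $\pi\ne0$ in degree $\dim\pi$, the Gelfand--Kirillov dimension.

In Section 3 we show that compact induction and derived smooth induction differ by boundedly many parabolically induced pieces. So the two dualities agree on finite cuspidal complexes. This also gives Theorem \ref{main2} a), an analogue of the admissibility of finitely generated cuspidal representations with complex coefficients. For those coefficients, the comparison of the two dualities through boundary strata is studied in \cite{BBK}. In characteristic $p$, smooth induction from an open subgroup has higher derived functors \cite{SS}, and these have to be controlled as well.

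In Section 4 we show that principal complexes are finite and that $\DD^n$ preserves them. The argument adapts Emerton's treatment of ordinary parts \cite{Em} and Herzig's comparison of compact and parabolic induction \cite{He}. Section 5 proves the following inequality. It is the only place where $F\ne\qp$ is used.

\begin{theorem}\label{dimension}
Suppose that $F\ne\qp$ and that $G$ is almost simple, simply connected, of rank $r$. If $\pi$ is admissible and $G$ acts nontrivially on $\pi$, then $\dim\pi>r$.
\end{theorem}

The case $r=1$ is due to Timmins \cite{Ti}; see \cite{ZH} for finer results on ${\rm GL}_2$. In Section 6 we show that the two dualities agree on a finite admissible complex up to principal representations. Their amplitudes are then incompatible unless the complex is principal.

\subsection{Notation}
Write $\O$ for the integers of $F$, $\varpi$ for a uniformizer and $d=[F:\qp]$. Fix a split model of $G$ over $\O$, with a Borel subgroup $B$ and a maximal torus $T\subset B$. Let $K$ be its group of $\O$-points and $\mathfrak g$ its Lie algebra over $\O$. For $m\ge2$, the group $K_m=\exp(p^m\mathfrak g)$ is uniform and normal in $K$. We write $Q=MU$ for a parabolic subgroup and $\bar Q=M\bar U$ for its opposite. All representations are smooth and over $k$, and induction is not normalized.

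\section{Recollections and complements}

This section collects the facts that we use from the literature, with some formal consequences.

\subsection{Finite complexes}
The definition of a finite complex makes sense for any $p$-adic Lie group $H$, for instance a discrete one.

\begin{lemma}\label{formal}
a) Finite complexes form a thick subcategory of $D^b(H)$. It contains every representation with a left resolution by finite sums of representations $\cind_C^H\sigma$.

b) $P\in D^b(H)$ is finite if $\varinjlim\Ext^i_H(P,V_\lambda)=0$ for all $i$ and all filtered systems $(V_\lambda)$ with zero colimit.

c) The highest nonzero cohomology group of a finite complex is finitely generated. If $H=\Z^b$, all its cohomology groups are.

d) Finiteness is preserved by restriction to an open subgroup of finite index, by compact induction from an open subgroup, and by inflation along a surjection with compact kernel.
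\end{lemma}

\begin{proof}
Part a) holds because $H^i(C,-)$ commutes with filtered colimits. For b), apply the hypothesis to the kernels and cokernels of the maps $V_\lambda\to\varinjlim V_\lambda$, for an arbitrary system.

If $H^a(P)$ is the highest cohomology group, then $\Hom(H^a(P),-)=\Ext^{-a}(P,-)$. Applying this to the finitely generated subrepresentations of $H^a(P)$ gives the first part of c). Over the noetherian ring $k[\Z^b]$ a finitely generated module is finite, so we may remove $H^a(P)$ and continue. Part d) follows from adjunction and the Hochschild--Serre spectral sequence.
\end{proof}

Let $\Delta=J\times\Z^b$, where $J$ is a torsion-free compact $p$-adic Lie group, and put $e=\dim J+b$. Poincar\'e duality \cite[\S3]{Hey} gives
\begin{equation}\label{PD}
\Ext^i_{H\times\Delta}(P,V)\simeq\Ext^{i-e}_H(R\Gamma(\Delta,P),V)
\end{equation}
for $P\in D^b(H\times\Delta)$ and any representation $V$ of $H$. In particular, $R\Gamma(\Delta,-)$ preserves finiteness.

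Let $J\subset G$ be an open torsion-free pro-$p$ subgroup. By induction on the lowest cohomology group, $P\in D^b(G)$ is zero (resp.\ admissible) if and only if $R\Gamma(J,P)$ is zero (resp.\ has finite-dimensional cohomology).

\subsection{Jacquet functors and principal complexes}
The functor $\Ind_Q^G$ is exact and commutes with filtered colimits. By Heyer \cite{Hey}, it has a left adjoint
$$\LL_Q:D^b(G)\to D^b(M),$$
which preserves admissibility. By adjunction, $\LL_Q$ preserves finiteness and is transitive in $Q$. A complex $P$ is cuspidal if and only if $\LL_QP=0$ for every maximal proper $Q$.

Let $\chi$ be a character of $T$, and let $Q_\chi$ be the largest standard parabolic subgroup to which it extends. By \cite{AHHV}, there are irreducible representations $I(\chi,Q)$, for $B\subset Q\subset Q_\chi$, such that the constituents of $\Ind_Q^G\chi$ are the $I(\chi,Q')$ with $Q\subset Q'\subset Q_\chi$, each occurring once. Descending induction on $Q$ gives:

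\begin{lemma}\label{generate}
The principal complexes form the thick subcategory generated by the representations $\Ind_Q^G\chi$. They are stable under parabolic induction and external tensor products.
\end{lemma}

We also use from \cite{AHHV} that the parabolic induction of an irreducible admissible representation is admissible of finite length.

\subsection{Smooth duality}\label{smooth}
For an admissible $\pi$, let $\dim\pi$ be the dimension of its dual as a module over the Iwasawa algebra. One has $\dim_k\pi^{K_m}=O(p^{m\dim\pi})$ \cite[Prop.~2.18]{EP}. Put
$$S^n(P)=\varinjlim_m\Ext^n_{K_m}(P,k).$$
This is a smooth representation of $G$. Kohlhaase \cite[\S\S3--5]{Ko} proves the following for admissible $\pi$.

(S1) $S^n(\pi)$ is admissible of dimension at most $n$, and is zero for $n>\dim\pi$.

(S2) If $\dim\pi\le n$, then $S^nS^n(\pi)\simeq\pi$ in the quotient by the admissible representations of dimension less than $n$.

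(S3) $S^n(\Ind_Q^G\chi)$ is either zero or of the form $\Ind_Q^G\chi'$.

By (S3) and Lemma \ref{generate}, each $S^n$ sends principal complexes to principal representations.

\subsection{Central isogenies}
Let $Z$ be the connected centre of $G$, and let $G_1\times\dots\times G_s$ be the simply connected cover of the derived group, with each $G_i$ almost simple. The map
$$\tilde G=Z\times G_1\times\dots\times G_s\to G$$
has finite central kernel $C$. Its image $G'$ is open, normal and of finite index, and $G=TG'$.

\begin{lemma}\label{isogeny}
Pullback to $\tilde G$ preserves finiteness and commutes with the functors $\LL_Q$. A complex is admissible, or principal, if and only if its pullback is.
\end{lemma}

\begin{proof}
Finiteness follows from Lemma \ref{formal} d). The right adjoint of pullback is $\Ind_{G'}^GR\Gamma(C,-)$. It commutes with parabolic induction, so the left adjoints commute. The assertion on admissibility is clear, and principal series pull back to principal series.

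Conversely, suppose that the pullback of $\pi$ is principal. Each constituent of $\pi|_{G'}$ is then a subquotient of some $\Ind_{B\cap G'}^{G'}\chi$. The induction of the latter to $G$ is $\Ind_B^G$ of a finite-dimensional representation of $T$. As $\pi\subset\Ind_{G'}^G\pi$, the result follows.
\end{proof}

\section{Compact induction and smooth induction}

In this section $G$ is semisimple of rank $r$, and $H$ is an auxiliary split reductive group. We describe the difference between the two inductions from $H\times K_m$ to $H\times G$. For $Q\subset G$, we abbreviate $\Ind_{H\times Q}^{H\times G}$ to $\Ind_Q$ and $\LL_{H\times Q}$ to $\LL_Q$.

\subsection{The comparison map}
Let $V$ be a representation of $H$, with trivial action of $K_m$. Let $R\Ind V$ be its image under the right adjoint of restriction from $H\times G$ to $H\times K_m$, and let $\partial_m(V)$ be the cone of $\cind V\to R\Ind V$. For $P\in D^b(H\times G)$ we obtain exact sequences
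\begin{equation}\label{nu}
\Ext^n_{H\times G}(P,\cind V)\xrightarrow{\ \nu\ }\Ext^n_{H\times K_m}(P,V)\to\Ext^n_{H\times G}(P,\partial_m(V)).
\end{equation}
The map $\nu$ is induced by evaluation at $1$.

\begin{proposition}\label{boundary}
There is an integer $N$, independent of $m$ and $V$, such that $\partial_m(V)$ is an iterated extension of at most $N$ objects $(\Ind_Q\tau)[i]$. Here $Q=MU$ is a maximal proper parabolic subgroup of $G$ and $\tau$ is a representation of $H\times M$.
\end{proposition}

The proof occupies the next two subsections.

\subsection{Filtration by distance to the walls}
Put $Y=G/K_m$, and let $K_y$ be the stabilizer of $y\in Y$. Let $R^i=H^i(R\Ind V)$. The cohomology of a complex is the colimit of its hypercohomology over compact open subgroups. So adjunction and Mackey's formula give, as in \cite{SS},
$$R^i=\varinjlim_{H',\,n}\ \prod_{y\in K_n\backslash Y}H^i(H'\times(K_n\cap K_y),V),$$
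where $H'$ runs over the torsion-free compact open subgroups of $H$. Thus an element of $R^i$ is represented by a $K_n$-equivariant family $(c_y)_{y\in Y}$. The transition maps are restrictions, and $H\times G$ acts by transport of structure. In particular, $R^i=0$ for $i>\dim_{\qp}(H\times G)$.

Let $\mathcal A$ be the algebra of functions $Y\to k$ which are invariant under some open subgroup. It acts equivariantly on $R^i$ by multiplication. For a dominant cocharacter $\lambda$, put $t_\lambda=\lambda(\varpi)^{-1}$. By the Cartan decomposition, each $y$ can be written
\begin{equation}\label{cartan}
y=\kappa\,t_\lambda\,\kappa'K_m,\qquad\kappa,\kappa'\in K,
\end{equation}
with a unique $\lambda=\lambda(y)$. For fixed $g\in G$, the difference $\lambda(gy)-\lambda(y)$ is bounded.

Let $\alpha_1,\dots,\alpha_r$ be the simple roots. The functions on whose support $\langle\alpha_j,\lambda(y)\rangle$ is bounded form a $G$-stable ideal $I_j\subset\mathcal A$, generated by an increasing sequence of idempotents. Since $G$ is semisimple, $I_1\cdots I_r$ is the ideal of finitely supported functions. Now $I_1\cdots I_rR^i$ equals $\cind V$ for $i=0$. It is zero for $i>0$, since finitely many classes of positive degree die on a small subgroup. Hence
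$$H^i(\partial_m(V))=R^i/I_1\cdots I_rR^i.$$
Filter this by the images of the $I_1\cdots I_jR^i$. Because the ideals are generated by idempotents, the $j$-th graded piece is an $\mathcal A$-submodule of $R^i/I_jR^i$, stable under $H\times G$. It remains to prove that every such submodule is parabolically induced.

\subsection{The stalks at infinity}
Fix $j$, write $\alpha=\alpha_j$, and let $Q=MU$ be the corresponding maximal parabolic subgroup. Every root of $U$ involves $\alpha$. So conjugation by $t_\lambda^{-1}$ contracts any compact subset of $U$ to $1$ as $\langle\alpha,\lambda\rangle\to\infty$, uniformly in the dominant $\lambda$.

Given $f\in C^\infty(G/Q)$, put $\tilde f(y)=f(\kappa Q)$, in the notation of \eqref{cartan}. The element $\kappa$ is defined up to $K\cap t_\lambda Kt_\lambda^{-1}$, which lies in $Q$ modulo $\varpi^{\langle\alpha,\lambda\rangle}$. Thus $\tilde f(y)$ is well defined when $\langle\alpha,\lambda\rangle$ is large, and we obtain a homomorphism of algebras
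$$C^\infty(G/Q)\to\mathcal A/I_j.$$

This homomorphism is $G$-equivariant. Indeed, fix $g$ and write $g\kappa=\kappa_1lu$, with $\kappa_1\in K$ and with $l\in M$, $u\in U$ in fixed compact sets. If $\langle\alpha,\lambda\rangle$ is large, then $t_\lambda^{-1}ut_\lambda\in K$. Moreover, the Cartan decomposition of $M$ gives $lt_\lambda\in\kappa_2t_\mu K$, with $\kappa_2\in K\cap M$. Here $\mu$ is $M$-dominant and at bounded distance from $\lambda$, hence dominant. The point of $G/Q$ attached to $gy$ is therefore $\kappa_1\kappa_2Q=g\kappa Q$.

A smooth representation with a compatible action of $C^\infty(G/Q)$ is induced from its stalk at the point $Q$, and the stalk functor is exact \cite[2.23]{BZ}. So the following lemma completes the proof of Proposition \ref{boundary}.

\begin{lemma}
$U$ acts trivially on the stalk of $R^i/I_jR^i$ at $Q$.
\end{lemma}

\begin{proof}
Let $u\in U$, and let $c$ be a family of level $H'\times K_n$. For $n'$ large, represent $uc-c$ at level $H'\times K_{n'}$. It suffices to show that this family vanishes at every point \eqref{cartan} with $\kappa\in K_{n'}(K\cap Q)$ and $\langle\alpha,\lambda\rangle\ge n'$. By equivariance we may take $\kappa\in K\cap Q$. If $n'$ is large, then $u\in K_y$ for all these $y$.

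The two components at $y$ are then the pullbacks of $c_y$ along the two maps
$$K_{n'}\cap K_y\to K_n\cap K_y,\qquad x\mapsto x\quad\text{and}\quad x\mapsto u^{-1}xu.$$
Let $\mathfrak l_y$ be the Lie lattice of $K_y$. The target is the uniform group with Lie lattice $\mathfrak l=p^n\mathfrak g\cap\mathfrak l_y$. Since $u\in K_y$, we have $(\Ad u^{-1}-1)\mathfrak l_y\subset p\mathfrak l_y$. For $n'$ large, independently of $y$, we also have $(\Ad u^{-1}-1)p^{n'}\mathfrak g\subset p^{n+1}\mathfrak g$. So the two maps agree modulo the Frattini subgroup $\exp(p\mathfrak l)$, and induce the same map on $H^1(-,k)$.

By Lazard's theorem \cite{La}, the mod $p$ cohomology of a uniform group is generated in degree one. The K\"unneth formula now shows that the two pullbacks are equal.
\end{proof}

\begin{corollary}\label{cuspidal}
Let $P\in D^b(H\times G)$ be finite, with $\LL_QP=0$ for every maximal proper $Q\subset G$. Then $R\Gamma(K_m,P)\in D^b(H)$ is finite.
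\end{corollary}

\begin{proof}
By Proposition \ref{boundary}, $\nu$ is an isomorphism. Its source commutes with filtered colimits in $V$, and we conclude by \eqref{PD}.
\end{proof}

\section{Duals of principal complexes}

Here $G$ is again reductive. Put $\CC(G)=C_c^\infty(G)$, with $G$ acting by left translation, and
$$\DD^n(P)=\Ext^n_G(P,\CC(G)),$$
with the action of $G$ coming from right translation. Note that $\CC(G)$ is injective over every compact open subgroup. We first record two general properties of $\DD^n$, and then compute it on principal complexes.

\subsection{Amplitude}

\begin{lemma}\label{amplitude}
Suppose that $G$ is semisimple of rank $r$.

a) If $H^j(P)=0$ for $j<b$, then $\DD^n(P)=0$ for $n>r-b$.

b) If $P$ is finite, then $\DD^n(P)=\varinjlim_m\Ext^n_G(P,\cind_{K_m}^Gk)$, and the maps $\nu$ define a $G$-equivariant map $\DD^n(P)\to S^n(P)$.
\end{lemma}

\begin{proof}
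Tensoring with the chain complex of the building gives any representation a resolution of length $r$ by sums of representations compactly induced from compact open subgroups. These have no higher Ext into $\CC(G)$, which proves a). For b), write $\CC(G)=\varinjlim C_c(G/K_m)$. Equivariance holds because evaluation at $1$ is invariant under conjugation.
\end{proof}

\subsection{A presentation of parabolic induction}
Let $Q=MU$ be proper, and let $z$ be a central element of $M$ which strictly contracts $U$. For a representation $W$ of $G$, put
$$\TT W=\varinjlim_{U'}W^{U'}.$$
The colimit is over increasing compact open subgroups $U'\subset U$, with the traces as transition maps. This is a smooth representation of $M$. Summation over $U$ identifies $\TT\CC(G)$ with $C_c^\infty(U\backslash G)=\Ind_Q^G\CC(M)$.

Let $C\subset M$ be a compact open subgroup and $\tau$ a character of $C$. Choose a point fixed by $C$ in the building of $M$. Let $J'=\bar U_0M_0U_0$ be a Moy--Prasad subgroup of $G$ at this point, deep enough that $M_0\subset\ker\tau$. Then $J=CJ'$ is a group, and $\tau$ extends to $J$ trivially on $J'$. On $W^{U_0}$ we have the operator
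$$h=\sum_{u\in U_0/zU_0z^{-1}}uz.$$
We write $W^{J,\tau}$ for the $\tau$-eigenspace of $J$.

\begin{lemma}\label{hecke}
The operator $h$ preserves $W^{J,\tau}$, and $W^{J,\tau}[h^{-1}]\simeq(\TT W)^{C,\tau}$, with $h$ corresponding to $z$.
\end{lemma}

\begin{proof}
Using the subgroups $z^{-n}U_0z^n$, we see that $\TT W=W^{U_0}[h^{-1}]$. Let $w\in(W^{U_0})^{C,\tau}$, and suppose that $w$ is fixed by $z^{-n}\bar U_0z^n$. Then $z^nw$ is fixed by $J'\cap z^nJ'z^{-n}=\bar U_0M_0\,z^nU_0z^{-n}$. Its trace to $J'$ is $h^nw$, so $h^nw\in W^{J,\tau}$. This applies to any $w$ when $n$ is large, and to $w\in W^{J,\tau}$ when $n=1$.
\end{proof}

Put $X=\cind_C^M\tau$ and $\mathcal X=\cind_J^G\tau$, and let $e\in\mathcal X$ be the canonical generator. Denote again by $h$ the endomorphism of $\mathcal X$ sending $e$ to $he$. It induces $h$ on $\Hom_G(\mathcal X,W)=W^{J,\tau}$. Fix $a\in k^\times$ and put $\bar X=X/(z-a)X$.

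\begin{lemma}\label{presentation}
There is an exact sequence
$$0\to\mathcal X\xrightarrow{\ h-a\ }\mathcal X\to\Ind_{\bar Q}^G\bar X\to0.$$
\end{lemma}

\begin{proof}
We have $\mathcal X=\CC(G)^{J,\tau^{-1}}$, with $G$ acting on the right. Apply Lemma \ref{hecke} to $W=\CC(G)$, with $(Q,z,\tau)$ replaced by $(\bar Q,z^{-1},\tau^{-1})$. The Hecke operator in question is our endomorphism $h$: both send $e$ to the bi-equivariant function supported on $Jz^{-1}J$ with value $1$ at $z^{-1}$. We obtain
$$\mathcal X[h^{-1}]\simeq C_c^\infty(\bar U\backslash G)^{C,\tau^{-1}}=\Ind_{\bar Q}^GX,$$
with $h$ corresponding to the action of $z$ on $X$. Inverting $h$ changes neither the kernel nor the cokernel of $h-a$, and $z-a$ is injective on $X$.
\end{proof}

\subsection{Computation of the dual}
For any representation $X'$ of $M$ there is a natural $M$-equivariant map $\varepsilon:X'\to\TT\Ind_{\bar Q}^GX'$. It sends $x$ to the class of the function supported on $\bar QU'$ and equal to $x$ on $U'$; this class does not depend on $U'$. As $H^1(U',\CC(G))=0$, the functor $\TT$ preserves the exactness of any extension of $\Ind_{\bar Q}^GX'$ by $\CC(G)$. Applying $\TT$ and pulling back along $\varepsilon$ gives a map
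$$\beta:\DD^1(\Ind_{\bar Q}^GX')\to\Ext^1_M(X',\TT\CC(G)),$$
which is $G$-equivariant and natural in $X'$.

\begin{lemma}\label{beta}
For $X'=\bar X$, the map $\beta$ is an isomorphism. The groups $\DD^n(\Ind_{\bar Q}^G\bar X)$ and $\Ext^n_M(\bar X,\TT\CC(G))$ vanish for $n\ne1$.
\end{lemma}

\begin{proof}
The representation $\CC(G)$ is injective over $J$, and $\TT\CC(G)$ is injective over $C$. So the two families of groups are the cohomology of the two-term complexes given by $h-a$ on $\CC(G)^{J,\tau}$ and by $z-a$ on $(\TT\CC(G))^{C,\tau}$. By Lemma \ref{hecke}, the natural map between these complexes is a quasi-isomorphism. Also $z-a$ is injective on $C_c^\infty(U\backslash G)$.

The map induced on cokernels is $\beta$. Indeed, the class of $e$ defines a map $X\to\TT\mathcal X$ which intertwines $z$ with $h$. Its composite with $\TT\mathcal X\to\TT\Ind_{\bar Q}^GX$ is $\varepsilon$. So it maps the presentation of $\bar X$ to the image under $\TT$ of the presentation in Lemma \ref{presentation}.
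\end{proof}

\begin{proposition}\label{principal}
Every principal complex $E$ is finite, and each $\DD^n(E)$ is principal.
\end{proposition}

\begin{proof}
By Lemma \ref{generate} we may take $E=\Ind_{\bar Q}^G\chi$. The cellular chain complex of the extended building $\mathcal B_M$ of $M$, twisted by $\chi$, is a finite resolution $X_\bullet$ of $\chi$. Its terms are finite sums of representations $\cind_C^M\tau$ as above. Thus $\chi$ is finite, and
$$\Ext^n_M(\chi,\CC(M))=\chi^{-1}\otimes H^n_c(\mathcal B_M,k).$$
By Borel--Serre \cite{BS}, this is zero or a twist of the Steinberg representation of $M$, so it is principal. This settles the case $Q=G$.

If $Q$ is proper, take $a=\chi(z)$. The complex $\bar X_\bullet=X_\bullet/(z-a)$ is quasi-isomorphic to the cone of $z-a$ on $\chi$, which is $\chi\oplus\chi[1]$. By Lemma \ref{presentation}, $E\oplus E[1]$ is finite. By Lemma \ref{beta} and the naturality of $\beta$,
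$$\DD^n(E\oplus E[1])\simeq\Ext^n_M(\chi\oplus\chi[1],\Ind_Q^G\CC(M))\simeq\Ind_Q^G\Ext^n_M(\chi\oplus\chi[1],\CC(M)).$$
For the second isomorphism, compute both sides using $X_\bullet$. The last representation is principal.
\end{proof}

\section{A lower bound for the dimension}

In this section $d\ge2$, and we prove Theorem \ref{dimension}. We let an abelian group isomorphic to $\O^r$ act on a sequence of vectors of increasing level. One of its $r$ factors contributes superlinear growth, by a rigidity theorem. Each of the others contributes linear growth, by interpolation.

\subsection{Invariant ideals}
Let $R_0=k[[\O]]$ be the completed group algebra, a power series ring in $d$ variables with maximal ideal $\m_0$. Let $\Gamma\subset\O^\times$ be an open subgroup. We use the following case of Chai's rigidity theorem \cite[Th.~4.3]{Ch}, valid over any algebraically closed field of characteristic $p$: a prime ideal of $R_0$ stable under an open subgroup of $\O^\times$ defines a formal subtorus.

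Such a subtorus corresponds to a $\qp$-subspace of $F$ stable under that open subgroup, so the prime is $0$ or $\m_0$. Applying this to minimal primes, we see that no $\Gamma$-stable ideal has a quotient of dimension one.

For an open ideal $\mathfrak b$, let $\ell(\mathfrak b)$ be the least $\ell$ such that $\m_0^\ell\subset\mathfrak b$.

\begin{lemma}\label{superlinear}
If the $\mathfrak b_n$ are open $\Gamma$-stable ideals with $\ell(\mathfrak b_n)\to\infty$, then $\length(R_0/\mathfrak b_n)/\ell(\mathfrak b_n)\to\infty$.
\end{lemma}

\begin{proof}
Write $\ell_n=\ell(\mathfrak b_n)$. Suppose, after passing to a subsequence, that $\length(R_0/\mathfrak b_n)\le c\,\ell_n$. Let $h_n$ be the Hilbert function of $R_0/\mathfrak b_n$. For $n$ large there is $i_n\in[\ell_n/4,\ell_n/2]$ with $h_n(i_n)\le5c\le i_n$. By Macaulay's theorem \cite[Th.~4.2.10]{BH}, $h_n(i)\le i$ implies $h_n(i+1)\le h_n(i)$. So the Hilbert function of $W_n=\m_0^{i_n}(R_0/\mathfrak b_n)$ lies between $1$ and $5c$ in all degrees less than $\ell_n/2$.

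Choose a nonprincipal ultrafilter $\mathcal U$, and let $k^*$ be the corresponding ultrapower of $k$. Then
$$W=\varprojlim_j\ \prod\nolimits_{\mathcal U}W_n/\m_0^jW_n$$
is a finitely generated $k^*[[\O]]$-module whose Hilbert function lies between $1$ and $5c$ in every degree. So it has dimension one. But $\Gamma$ acts semilinearly on $W$, so its annihilator is $\Gamma$-stable. This contradicts the rigidity theorem over $k^*$.
\end{proof}

\subsection{Choice of roots}
Let $G$ be as in Theorem \ref{dimension}.

\begin{lemma}
There are a long root $\theta$, distinct roots $\gamma_1,\dots,\gamma_{r-1}$ and a rational cocharacter $\xi$ such that $|\langle\alpha,\xi\rangle|\le1$ for every root $\alpha$, and
$$\langle\theta,\xi\rangle=\langle\gamma_i,\xi\rangle=\langle\gamma_i,\theta^\vee\rangle=1.$$
\end{lemma}

\begin{proof}
Use Bourbaki's coordinates.

In type $A$, take for $\xi$ the first coordinate, $\theta=e_1-e_{r+1}$ and $\gamma_i=e_1-e_{i+1}$. In type $C$, take for $\xi$ half the sum of the coordinates, $\theta=2e_1$ and $\gamma_i=e_1+e_{i+1}$.

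In types $B,D,E,F$, take for $\xi$ the first coordinate and $\theta=e_1+e_2$. Choose the $\gamma_i$ among those of $e_1$ and $e_1\pm e_j$ ($j\ge3$) which are roots; there are at least $r-1$ of them.

In type $G_2$, use the subsystem $A_2$ of long roots, whose convex hull contains the short roots.
\end{proof}

Each $\beta_i=\theta-\gamma_i$ is a root, with $\langle\beta_i,\xi\rangle=0$ and $\langle\beta_i,\theta^\vee\rangle=1$. The only root $\alpha$ with $\langle\alpha,\theta^\vee\rangle\ge2$ is $\theta$. Hence the root groups $U_\theta,U_{\gamma_1},\dots,U_{\gamma_{r-1}}$ commute with each other. Moreover $U_{\beta_i}$ commutes with all of them except $U_{\gamma_i}$, and $[U_{\beta_i},U_{\gamma_i}]=U_\theta$.

Let $A\simeq\O^r$ be the group of $\O$-points of $U_\theta\prod U_{\gamma_i}$. Then $R=k[[A]]$ is a regular local ring of dimension $D=rd$. For $b\in\O$, write $[b]_0$ and $[b]_i$ for the corresponding elements of $U_\theta$ and $U_{\gamma_i}$. We embed $R_0$ in $R$ using $U_\theta$.

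\subsection{Proof of Theorem \ref{dimension}}
The conjugates of $U_\theta$ generate $G$, so some $v\in\pi$ is not fixed by $U_\theta$. Let $K_a$ fix $v$. Choose $c\ge1$ such that $c\xi$ is a cocharacter, and put $t=(c\xi)(p)$. The vector $t^mv$ is fixed by $K_{a+cm}$, which is normalized by $A$. Thus, if $\mathfrak a\subset R$ is its annihilator,
\begin{equation}\label{count}
\dim_k\pi^{K_{a+cm}}\ge\length(R/\mathfrak a).
\end{equation}

Choose $b\in\O$ and $s\geq0$ such that the element of $U_\theta$ with coordinate $p^{-s}b$ moves $v$. For $m$ large, put $N=p^{cm-s}$. Then
$$([b]_0-1)^N=[Nb]_0-1\notin\mathfrak a.$$
We will show that $\length(R/\mathfrak a)/N^r\to\infty$ as $m\to\infty$. By \eqref{count} and \S\ref{smooth}, this gives $\dim\pi>r$.

\smallskip
\emph{Symmetries of $\mathfrak a$.}
The element $t$ commutes with $T$ and with the $U_{\beta_i}$. So $\mathfrak a$ is stable under $T\cap K_a$ and under each $U_{\beta_i}\cap K_a$. In particular there is an integer $e\geq0$, independent of $m$, such that $\mathfrak a$ is stable under the automorphisms
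\begin{equation}\label{shear}
[b']_0\mapsto[b']_0,\qquad[b']_i\mapsto[b']_i\,[y_ib']_0,\qquad y_1,\dots,y_{r-1}\in p^e\O.
\end{equation}

\smallskip
\emph{A valuation.}
By the Brian\c con--Skoda theorem \cite[\S13.3]{HS}, the integral closure of $\mathfrak a^D$ is contained in $\mathfrak a$. The valuative criterion \cite[\S6.8]{HS} then gives a discrete valuation $w\geq0$ on $R$ with $Nw([b]_0-1)<Dw(\mathfrak a)$. It is centred at the maximal ideal, as $\mathfrak a$ is open. Rescale it so that $w(\m_0)=1$. Let $\mathcal W$ be the set of its translates under $T\cap K_a$. Each $w'\in\mathcal W$ satisfies
$$w'(\m_0)=1,\qquad w'(\mathfrak a)\ge N/D.$$
Put
$$\mathfrak b=\{f\in R_0:\ w'(f)\ge N/2D\text{ for all }w'\in\mathcal W\}.$$
This is an open ideal, stable under $\Gamma=\theta(T\cap K_a)$, and $\ell(\mathfrak b)\ge N/2D$. By Lemma \ref{superlinear},
\begin{equation}\label{first}
\length(R_0/\mathfrak b)/N\to\infty.
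\end{equation}

\smallskip
\emph{Interpolation.}
Let $\mu=p^{dj}$ be the largest power of $p^d$ such that $2rp^{e+1}\mu\le N/2D$. Then $\mu/N$ is bounded below by a positive constant. Let $\mathcal Y$ be a set of representatives for $p^e\O/p^{e+j}\O$; it has $\mu$ elements. Choose a $\Z_p$-basis $b_1,\dots,b_d$ of $\O$. For $c_1,\dots,c_d\in k$ put
$$X_i=\sum_lc_l[b_l]_i,\qquad X_i(y)=\sum_lc_l[b_l]_i[yb_l]_0.$$
We choose the $c_l$ so that
$$w'\bigl(X_i(y)-X_i(y')\bigr)=\min_lw'\bigl([(y-y')b_l]_0-1\bigr)$$
for all $i$, all $y\ne y'$ in $\mathcal Y$ and all $w'\in\mathcal W$. Each of these conditions excludes a proper subspace of $k^d$. Only finitely many subspaces occur, since $T\cap K_a$ acts through a finite group on $R$ modulo any power of its maximal ideal. So such a choice exists.

If $y\not\equiv y'$ modulo $p^n$, then $(y-y')\O\supset p^n\O$, so the minimum above is at most $p^n$. Since $d\ge2$, for each $y\in\mathcal Y$ we get
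\begin{equation}\label{lagrange}
\sum_{y'\ne y}w'\bigl(X_i(y)-X_i(y')\bigr)\le\sum_{n=0}^{j-1}\mu p^{-dn}\,p^{e+n+1}\le2p^{e+1}\mu.
\end{equation}

Now let $f$ be a polynomial over $R_0$ in $r-1$ variables, of degree less than $\mu$ in each, such that $f(X_1,\dots,X_{r-1})\in\mathfrak a$. By \eqref{shear}, we have $f(X_1(y_1),\dots,X_{r-1}(y_{r-1}))\in\mathfrak a$ for all $y_i\in\mathcal Y$. Apply Lagrange's formula in each variable, using \eqref{lagrange} to bound the denominators. For each $w'\in\mathcal W$, the coefficients of $f$ have valuation at least
$$N/D-2(r-1)p^{e+1}\mu\ge N/2D.$$
So they lie in $\mathfrak b$. It follows that
$$\length(R/\mathfrak a)\ge\mu^{r-1}\length(R_0/\mathfrak b).$$
Together with \eqref{first}, this proves the theorem. \qed

\section{Proof of the main results}

The central step is the following statement, which we prove in \S\S\ref{approxsec}--\ref{generalsec}. The results of the introduction are deduced afterwards.

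\begin{theorem}\label{core}
If $F\ne\qp$, every finite admissible complex is principal.
\end{theorem}

We argue by induction on the semisimple rank. So, for each group considered below, we assume the theorem for its proper Levi subgroups. In particular, the functors $\LL_Q$ with $Q$ proper send finite admissible complexes to principal ones. By Proposition \ref{principal}, this applies to principal complexes.

\subsection{Removing the boundary}\label{approxsec}
We use the notation of Section 3.

\begin{lemma}\label{approx}
Let $P\in D^b(H\times G)$ be finite, with $\LL_QP$ principal for every maximal proper $Q\subset G$.

a) There is a triangle $P'\xrightarrow{\phi}P\to E$, with $E$ principal and $P'$ finite, such that for all $m,n,V$
$$\phi^*\Ext^n_{H\times K_m}(P,V)\subset\nu\bigl(\Ext^n_{H\times G}(P',\cind V)\bigr).$$

b) $R\Gamma(K_m,P)\in D^b(H)$ is finite.
\end{lemma}

\begin{proof}
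a) Put $P_0=P$, and let $P_{i+1}$ be the fibre of the unit map
$$P_i\to\bigoplus_Q\Ind_Q\LL_QP_i,$$
the sum being over the maximal proper standard parabolic subgroups. If the cone of $P_i\to P$ is principal, then so are the $\LL_QP_i$, and hence so is the cone of $P_{i+1}\to P$. Thus all these cones are principal, and the $P_i$ are finite by Proposition \ref{principal}.

By adjunction, any map from $P_i$ to a shift of some $\Ind_Q\tau$ vanishes on $P_{i+1}$. With $N$ as in Proposition \ref{boundary}, any map from $P$ to a shift of $\partial_m(V)$ therefore vanishes on $P_N$. By \eqref{nu}, we may take $P'=P_N$.

b) The complex $R\Gamma(K_m,E)$ is principal, as one checks on the generators of Lemma \ref{generate}. So it is finite. Let $(V_\lambda)$ be a filtered system with zero colimit. The kernel of $\phi^*$ on $\Ext^n_{H\times K_m}(P,V_\lambda)$ is a quotient of $\Ext^n_{H\times K_m}(E,V_\lambda)$, whose colimit is zero by \eqref{PD}. The image of $\phi^*$ has zero colimit by a), since $P'$ is finite. Conclude by \eqref{PD} and Lemma \ref{formal} b).
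\end{proof}

\subsection{Almost simple groups}\label{simplesec}
Let $G$ be almost simple and simply connected, of rank $r$. Suppose that $P$ is finite, admissible and not principal. Let $b$ be the least integer such that $H^b(P)$ is not principal. The truncation $\tau_{<b}P$ is finite by Proposition \ref{principal}, so we may replace $P$ by $\tau_{\ge b}P$.

\begin{lemma}\label{highS}
$S^n(P)$ is principal for $n>r-b$.
\end{lemma}

\begin{proof}
Take the triangle of Lemma \ref{approx}, with $H$ trivial. We have $\DD^n(P)=0$ by Lemma \ref{amplitude}. So $\DD^n(P')$ embeds in $\DD^{n+1}(E)$, and is principal by Proposition \ref{principal}. Taking $V=k$ and passing to the colimit over $m$, we see that the image of $S^n(P)\to S^n(P')$ lies in that of $\DD^n(P')$. So this image is principal. The kernel is a quotient of $S^n(E)$, so it is principal as well.
\end{proof}

Let $\SS_\delta$ be the Serre subcategory generated by the principal representations and the admissible representations of dimension at most $\delta$. By Theorem \ref{dimension}, all objects of $\SS_r$ are principal. For an admissible $\pi$ which is not principal, let $\delta(\pi)>r$ be the least $\delta$ with $\pi\in\SS_\delta$. By (S1) and (S3), $S^a$ maps $\SS_\delta$ into $\SS_{\min(a,\delta)}$, and into the principal representations if $a>\delta$.

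\begin{lemma}\label{topS}
If $\delta=\delta(\pi)$, then $S^\delta(\pi)\notin\SS_{\delta-1}$.
\end{lemma}

\begin{proof}
By the preceding remark, $S^\delta$ induces an exact contravariant endofunctor of $\SS_\delta/\SS_{\delta-1}$. The representation $\pi$ has a subquotient of dimension at most $\delta$ which is nonzero in this category. By (S2), that subquotient is not killed by $S^\delta$. So neither is $\pi$.
\end{proof}

Among the $j$ such that $H^j(P)$ is not principal, choose one maximizing $n=\delta(H^j(P))-j$, and put $\delta=\delta(H^j(P))$. Then $n\ge\delta(H^b(P))-b>r-b$. Consider the spectral sequence
$$E_2^{a,-i}=S^a(H^i(P))\ \Longrightarrow\ S^{a-i}(P).$$
By the maximality of $n$, all its terms of total degree $n+1$ are principal. So the differentials leaving $E^{\delta,-j}$ have principal image. Those arriving there come from terms with $a<\delta$, which lie in $\SS_{\delta-1}$. By Lemma \ref{topS}, $E_\infty^{\delta,-j}\notin\SS_{\delta-1}$. Hence $S^n(P)$ is not principal, contradicting Lemma \ref{highS}. This proves Theorem \ref{core} for $G$.

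\subsection{The general case}\label{generalsec}
By Lemma \ref{isogeny}, we may assume that $G=Z\times G_1\times\dots\times G_s$. Let $P$ be finite and admissible, and fix $i$. Let $K_m'$ be the congruence subgroups of $\prod_{l\ne i}G_l$, and let $Z'\subset Z$ be a torsion-free open subgroup of finite index.

By Lemma \ref{approx} b), $R\Gamma(K_m',P)$ is finite over $Z\times G_i$. By Lemma \ref{formal} d) and \eqref{PD}, $R\Gamma(Z'\times K_m',P)$ is then finite over $G_i$. It is also admissible. So it is principal, by \S\ref{simplesec}.

Each vector of an admissible representation lies in a finite-dimensional $Z$-stable subspace. As $k=\overline{\bf F}_p$, the group $Z$ acts on this subspace through a finite quotient. Therefore
$$H^j(P)=\varinjlim_{Z',\,m}H^j(Z'\times K_m',P).$$
It follows that each $v\in H^j(P)$ generates a principal representation $k[G_i]v$ of $G_i$. Now $k[G]v$ is a quotient of $k[Z]v\boxtimes k[G_1]v\boxtimes\dots\boxtimes k[G_s]v$, so it is principal. (This also covers the case $s=0$, which starts the induction.)

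The highest cohomology group of $P$ is finitely generated, by Lemma \ref{formal} c). So it is principal, hence finite. We may remove it and repeat the argument. This completes the proof of Theorem \ref{core}. \qed

\subsection{Detection of finite complexes}
Let $F$ be arbitrary again. Write $Z=\Lambda\times Z_0$, with $\Lambda$ a lattice and $Z_0$ compact, and let $Z_1\subset Z_0$ be open and torsion-free. Let $J$ be one of the congruence subgroups of $G_1\times\dots\times G_s$. For $P\in D^b(G)$, pulled back to $\tilde G$, put
$$C(P)=R\Gamma(Z_1\times J,P)\in D^b(k[\Lambda]).$$
For a maximal ideal $\n\subset k[\Lambda]$, let $P_\n$ be the tensor product of $P$ with the Koszul resolution of $k[\Lambda]/\n$. It lies in the thick subcategory generated by $P$.

\begin{lemma}\label{centre}
Suppose that $P$ is finite and that $R\Gamma(J,P)$ is finite over $Z$. Then each $P_\n$ is finite and admissible. The set of $\n$ with $P_\n\ne0$ is nonempty if $P\ne0$. If this set is finite, then $P$ is admissible.
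\end{lemma}

\begin{proof}
By \eqref{PD} and Lemma \ref{formal}, $C(P)$ has finitely generated cohomology over $k[\Lambda]$. Thus $C(P_\n)=C(P)\otimes^{\bf L}k[\Lambda]/\n$ has finite-dimensional cohomology, which is nonzero exactly when $\n$ lies in the support of $C(P)$. All the assertions follow from the criterion at the end of \S2.1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} and of Theorem \ref{main} a)]
Theorem \ref{main2} a) is Corollary \ref{cuspidal} with $H$ trivial.

Now let $P\ne0$ be finite, and choose a standard $Q$ minimal such that $\LL_QP\ne0$. Then $\LL_QP$ is finite and cuspidal. By adjunction and the facts on induction in \S2.2, it suffices to prove the two detection statements for $\LL_QP$. So assume that $P$ is cuspidal.

By Lemma \ref{isogeny} and Corollary \ref{cuspidal} with $H=Z$, Lemma \ref{centre} applies. So some $P_\n$ is nonzero, finite and admissible. Its highest cohomology group is finitely generated and admissible, so it has an irreducible admissible quotient $\pi$. Then $\Ext^*_G(P_\n,\pi)\ne0$, and hence $\Ext^*_G(P,\pi)\ne0$.

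If $F\ne\qp$, then $\pi$ is principal by Theorem \ref{core}. Lemma \ref{generate} then shows that $\Sigma(P)$ is nonempty.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
The last assertion is in Proposition \ref{principal}, and the equivalence of (i) and (ii) follows from Theorem \ref{core}.

Assume (ii). Then each $\LL_QP$ is finite and admissible, hence principal. If $\Ext^*_M(\LL_QP,\chi)\ne0$, then $\chi$ agrees on the connected centre of $M$ with the central character of one of the finitely many constituents of $\LL_QP$. As $\tilde M\to M$ has finite cokernel, this leaves finitely many $\chi$. So (iii) holds.

Assume (iii). By transitivity, $\Sigma(\LL_QP)$ is finite for each proper $Q$. By induction on the semisimple rank, $\LL_QP$ is therefore principal. By Lemmas \ref{isogeny} and \ref{approx} b), with $H=Z$, Lemma \ref{centre} applies to $P$. If $P_\n\ne0$, part a) gives a pair $(Q,\chi)\in\Sigma(P_\n)\subset\Sigma(P)$, and $\n$ must be the kernel of $\chi$ on $k[\Lambda]$. So only finitely many $P_\n$ are nonzero, and $P$ is admissible.
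\end{proof}

\subsection{Nilpotence}

\begin{proof}[Proof of Corollary \ref{nilp}]
a) Let $f$ be the endomorphism. Regard $k[u^{\pm1}]$ as the representation $\cind_{\O^\times}^{F^\times}k$, with $u$ the action of $\varpi$. By Lemma \ref{formal} d), $P\otimes k[u^{\pm1}]$ is finite for the split group $G\times F^\times$. For a character $\eta$ of $F^\times$,
$$\Ext^*_{G\times F^\times}(P\otimes k[u^{\pm1}],\Ind_Q^G\chi\boxtimes\eta)=\Ext^*_G(P,\Ind_Q^G\chi)\otimes H^*(\O^\times,\eta).$$
On this space $1-uf$ acts as $1-\eta(\varpi)f$, which is invertible. By Theorem \ref{main} a), applied to its cone, $1-uf$ is an automorphism of $P\otimes k[u^{\pm1}]$.

Since $P$ is finite, $\Hom_G(P,P\otimes k[u^{\pm1}])=\End(P)[u^{\pm1}]$. So $1-uf$ has a one-sided inverse which is a Laurent polynomial. In the ring of Laurent series its inverse is $\sum_{n\ge0}u^nf^n$. Hence $f$ is nilpotent.

b) A compact object lies in the thick subcategory generated by the compact generator $\cind_{K_2}^Gk$. So the total dimension of $\Ext^*_G(P,\Ind_Q^G\chi)$ is at most a constant times that of $H^*(K_2,\Ind_Q^G\chi)$. The latter is finite and does not depend on $\chi$, because $\chi$ is trivial on pro-$p$ subgroups. The duals of these Ext groups are therefore $\End(P)$-modules of bounded dimension. By a), the intersection of their annihilators is a nil ideal.
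\end{proof}

\end{document}
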